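\documentclass[12pt]{amsart}
\usepackage[left=3cm,right=3cm,top=3.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dimH}{\dim_{\mathrm{H}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\subjclass[2020]{Primary 28A80, Secondary 37C45, 37D35}

\begin{document}
\title[Phase Transitions of Self-similar Measures]{Phase Transitions of Equicontractive Self-similar Measures with Arbitrary Overlaps}
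\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^q$-spectrum of a self-similar measure in $\R$ with a common contraction ratio has at most one phase transition in the range $q>0$.
No separation condition is assumed.
The spectrum is differentiable on $(0,1]$, and on $(1,\infty)$ it can fail to be differentiable only at the point where it leaves the line $q-1$.
In particular, it is continuously differentiable on $(0,\infty)$ whenever the measure has dimension less than $1$.
This removes the finite type hypothesis from a theorem of Feng, up to one unavoidable exceptional point, and it applies to every Bernoulli convolution.
The main step is a uniqueness theorem for equilibrium states, which combines the entropy--energy argument for one-dimensional systems with Hochman's inverse theorem on logarithmically many scales.
\end{abstract}

\maketitle
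\tableofcontents

\section{Introduction}
An \emph{equicontractive iterated function system} (IFS) is a finite family of maps $S_i(x)=\lambda x+d_i$, $i\in\cI$, where $0<|\lambda|<1$ and $d_i\in\R$.
Together with a positive probability vector $(p_i)_{i\in\cI}$, it determines a unique Borel probability measure satisfying
\[
    \mu=\sum_{i\in\cI}p_i\,\mu\circ S_i^{-1}.
\]
The best known of these \emph{self-similar measures} are the Bernoulli convolutions, for which there are two maps.

The fine structure of $\mu$ is described by the sets $K(\alpha)$ of points $x$ at which $\log\mu(B(x,t))/\log t\to\alpha$ as $t\to0$.
Its coarse counterpart is the \emph{$L^q$-spectrum}
\[
    \tau(q)=\liminf_{t\to0}\frac{\log\sup\sum_j\mu(B(x_j,t))^q}{\log t},
\]
with the supremum taken over packings by closed balls centred in the support of $\mu$.
The \emph{multifractal formalism} holds at $\alpha$ if $\dimH K(\alpha)$ equals $\tau^*(\alpha)=\inf_q\{q\alpha-\tau(q)\}$.

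The function $\tau$ is concave, and a point at which it is not differentiable is called a \emph{phase transition}.
These points are the main obstacle in the general theory.
For instance, Feng \cite{fen2007} verified the formalism at $\alpha=\tau'(q)$ for every self-similar measure and every $q\geq1$, provided that the derivative exists.
Concavity alone allows a dense set of exceptions.
Our goal in this paper is to locate all possible phase transitions with $q>0$.

\subsection{Differentiability in the presence of overlaps}
An \emph{exact overlap} is a pair of distinct words which give the same composition of the maps $S_i$.
Differentiability of $\tau$ has been understood in two situations.

In the first, exact overlaps are allowed but have a finite description.
Under the finite type condition, Feng \cite{fen2003} expressed $\mu$ by products of finitely many non-negative matrices and deduced that $\tau$ is differentiable on $(0,\infty)$.
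This covers Bernoulli convolutions for which $1/\lambda$ is a Pisot number.
Rutar \cite{rut2023} extended the matrix construction to every IFS of similarities in $\R$.
Using also work of Deng and Ngai, he obtained differentiability for a family with exact overlaps and incommensurable ratios.
These arguments rely on the weak separation condition of Lau and Ngai \cite{ln1999}, which bounds the size of the matrices.

In the second situation there are no exact overlaps, and $\tau$ is given by an explicit formula.
Under exponential separation, this formula is due to Shmerkin \cite{shm2019} for $q\geq1$ and to Barral and Feng \cite{bf2021} for $0<q<1$.
It shows that there is at most one phase transition with $q>0$, and that one can occur.

Neither approach applies when there are exact overlaps of infinite type, as happens when $1/\lambda$ is a Salem number.
Here the matrices have unbounded size and no closed formula is available.
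In his study of this case, Feng \cite[Sec.~1]{fen2012} recorded as open the question of whether the spectrum of a Bernoulli convolution is differentiable on $(0,\infty)$ for each $\lambda$.
The recent solution of the exact overlaps conjecture \cite{kk2026,oai2026} expresses $\dimH\mu$ through an entropy rate, but does not address the regularity of $\tau$.

\subsection{Summary of main results}
Our main result has no hypotheses on the overlaps, the parameters, or the probabilities.
\begin{theorem}\label{t:main}
    Let $\mu$ be any equicontractive self-similar measure in $\R$, and set $q_0=\sup\{q\geq1:\tau(q)=q-1\}$.
    Then
    \begin{enumerate}
        \item $\tau$ is differentiable at every $q\in(0,1]$, with $\tau'(1)=\dimH\mu$, and
        \item $\tau$ is differentiable at every $q\in(1,\infty)\setminus\{q_0\}$.
    \end{enumerate}
    In particular, if $\dimH\mu<1$, then $\tau$ is continuously differentiable on $(0,\infty)$.
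\end{theorem}
See Section~\ref{ss:diff} for the proof.
The exceptional point cannot be removed (Section~\ref{ss:bern}).
Nor can the range be extended to $q<0$, where the golden mean Bernoulli convolution already has a phase transition \cite{fen2005}.

Combining Theorem~\ref{t:main} with the theorem of Feng \cite{fen2007} quoted above gives the following.
\begin{corollary}
    Every equicontractive self-similar measure in $\R$ satisfies the multifractal formalism at $\tau'(q)$ for all $q\geq1$, with the possible exception of $q=q_0>1$.
\end{corollary}
For Feng's question, Theorem~\ref{t:main} gives a positive answer whenever the dimension is less than $1$, and leaves a single value of $q$ to be examined otherwise.
\begin{corollary}\label{c:bern}
    Every Bernoulli convolution, biased or not, has at most one phase transition with $q>0$.
    The unbiased Bernoulli convolutions associated with the two quartic Salem numbers in $(1,2)$ have none.
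\end{corollary}

We deduce Theorem~\ref{t:main} from a statement about shift-invariant measures $m$ on $\cI^\Z$.
Let $g(m)$ be the entropy rate of the random composition $S_{\omega_0}\circ\cdots\circ S_{\omega_{n-1}}$, and let $D(m)$ be the relative entropy rate of $m$ with respect to $p^\Z$.
Both are measured in base $1/|\lambda|$.
An \emph{equilibrium state} for $q$ is a minimizer of $qD+(q-1)g$.
\begin{theorem}\label{t:unique}
    Let $q>0$, and let $m$ be an ergodic equilibrium state for $q$ with $g(m)<1$.
    \begin{enumerate}
        \item If $q\leq1$, there is no other equilibrium state for $q$.
        \item If $q>1$, there is no other ergodic equilibrium state $m'$ for $q$ with $g(m')<1$.
    \end{enumerate}
\end{theorem}
The proof, in Section~\ref{s:unique}, follows Landau's entropy--energy argument (see \cite{ss1981}).
If two states coexist, then switching from one to the other at a random time between $0$ and $N$ gains entropy of order $\log N$.
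This is a contradiction if the junction costs $o(\log N)$.
For finite type systems the cost is bounded, but in general a counting argument only gives $C\log N$ with $C$ large.

The key observation is that the entropy at stake can be seen in $\R$ within $O(\log N)$ scales, after passing to an algebraic IFS with the same exact overlaps.
If it had order $\log N$, it would have positive density on these scales.
Hochman's inverse theorem \cite{hoc2014} would then produce more entropy than a state with $g(m)<1$ can supply.

To connect equilibrium states with $\tau$, we need a dimension formula for ergodic measures (Proposition~\ref{p:dim}) and a variational formula (Proposition~\ref{p:var}).
These extend results in \cite{jr2021,kk2026,oai2026} and \cite{bf2021,shm2019} respectively, and we prove them in the required generality.

\subsection{Limitations and future work}
The common contraction ratio is essential to our bound on the junction.
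We do not know whether Theorem~\ref{t:main}(i) holds when the ratios are incommensurable.
We also do not decide whether the transition at $q_0$ occurs for a given Salem number, and the method gives no information about higher derivatives.

\subsection{Notational conventions}
Passing to the second iterate and changing coordinates, we assume that $0<\lambda<1$ and $0\leq d_i\leq1-\lambda$.
From now on, \emph{all logarithms and entropies are in base $1/\lambda$}, and $\gamma=\log2$.
The letter $C$ denotes positive constants, which may change from line to line and depend only on the IFS and on $q$.

We write $H$ for Shannon entropy and $I$ for mutual information.
For a real random variable $\xi$, or for its law, we set $H_t(\xi)=H(\fl{\lambda^{-t}\xi})$, and we define $H_t(\xi\mid G)$ in the same way.
The value of $H_t(\xi)$ changes by at most $C$ if $\xi$ is translated, if $\xi$ is perturbed by at most $\lambda^t$, or if $t$ is changed by a bounded amount.
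We use this without comment.
A \emph{random word} always has a non-random length.

\section{Encoding exact overlaps}
\subsection{Words and coarse codes}
For a word $u=u_0\cdots u_{n-1}$, write $p_u=p_{u_0}\cdots p_{u_{n-1}}$ and
\[
    X(u)=\sum_{k<n}\lambda^kd_{u_k}\in[0,1],\qquad Y(u)=\lambda^{-n}X(u),\qquad V(u)=\fl{Y(u)}.
\]
The exact overlaps are the pairs of words of equal length with the same value of $X$.
Note that
\begin{equation}\label{e:concat}
    Y(uv)=\lambda^{-|v|}\bigl(Y(u)+X(v)\bigr)=\lambda^{-|v|}Y(u)+Y(v).
\end{equation}
\begin{definition}
    A map $\phi$ on words is a \emph{coarse code} if the following holds for all fixed lengths of $u$ and $v$.
    Given $\phi(uv)$, there are at most $C$ possible values of $\phi(u)$; and given $u$ and $\phi(uv)$, there are at most $C$ possible values of $\phi(v)$.
\end{definition}
By \eqref{e:concat}, $V$ is a coarse code.
For any coarse code and any random words $A$ and $B$, the chain rule gives
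\begin{align}
    H(\phi(AB))&\geq H(\phi(A))+H(\phi(AB)\mid\phi(A))-C,\label{e:chain}\\
    H(AB\mid\phi(AB))&\leq H(A\mid\phi(A))+H(B\mid\phi(B))+C.\label{e:sub}
\end{align}
When $A$ and $B$ are independent, \eqref{e:sub} reads
\begin{equation}\label{e:super}
    H(\phi(AB))\geq H(\phi(A))+H(\phi(B))-C.
\end{equation}

\subsection{An algebraic model}
We call an IFS \emph{algebraic} if $\lambda$ and all the $d_i$ are algebraic numbers.
\begin{lemma}\label{l:model}
    There is an algebraic equicontractive IFS, indexed by $\cI$, with the same exact overlaps as $\{S_i\}_{i\in\cI}$ and with ratio $0<\lambda'\leq\lambda$.
\end{lemma}
\begin{proof}
    Choose a basis $(e_j)$ for the span of the $d_i$ over $\Q(\lambda)$, scaled so that $d_i=\sum_jA_{i,j}(\lambda)e_j$ with $A_{i,j}\in\Z[t]$.
    Then $X(u)=X(v)$ if and only if all of the polynomials $\sum_kt^k(A_{u_k,j}(t)-A_{v_k,j}(t))$ vanish at $\lambda$.
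    Their coefficients are bounded independently of $u$ and $v$.

    If $\lambda$ is algebraic, set $\lambda'=\lambda$.
    Otherwise set $\lambda'=1/b$, where the integer $b\geq1/\lambda$ exceeds this bound.
    A non-zero integer polynomial vanishing at $1/b$ has leading coefficient divisible by $b$.
    So in both cases, one of the above polynomials vanishes at $\lambda'$ exactly when it vanishes at $\lambda$.
    Now take the translations $\sum_jA_{i,j}(\lambda')e_j'$, where the $e_j'$ are real algebraic numbers which are linearly independent over $\Q(\lambda')$.
    A rational change of coordinates restores our normalization.
\end{proof}
The next lemma is a form of Garsia's separation argument; compare the dual IFS in \cite{bf2021}.
\begin{lemma}\label{l:code}
    An algebraic IFS has a coarse code $U$ with the following properties, for words $v$ of any given length $n$.
    \begin{enumerate}
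        \item $X(v)$ determines $U(v)$, and $U(v)$ determines $V(v)$.
        \item Given $U(v)$, there are at most $(n+1)^C$ possible values of $Y(v)$, and they are $(n+1)^{-C}$-separated.
        \item Given $X(uv)$, where $u$ has any fixed length, there are at most $(n+1)^C$ possible values of $X(v)$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Let $\mathbb{K}\subset\R$ be a number field containing the parameters.
    Let $E$ be the finite set of places $w$ of $\mathbb{K}$ with $|\lambda|_w<1$; it contains the given real place.
    For $w\in E$, partition the completion $\mathbb{K}_w$ into intervals $[j,j+1)$, unit squares, or cosets of the valuation ring, as appropriate.
    Let $U(v)$ list the cells containing $Y(v)$.
    Then (i) is clear.
    For $w\in E$, the quantity $|X(v)|_w$ is bounded, and a set of bounded diameter meets boundedly many cells.
    Thus $U$ is a coarse code by \eqref{e:concat}.

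    If $|\lambda|_w>1$, then $|Y(v)|_w$ is bounded.
    If $|\lambda|_w=1$, then $|X(v)|_w=|Y(v)|_w$ is at most $Cn$ for Archimedean $w$, and at most $\max_i|d_i|_w$ otherwise.
    Now consider either of the differences
    \begin{align*}
        z&=Y(v)-Y(v')&&\text{where }U(v)=U(v'),\\
        z&=X(v)-X(v')=Y(u')-Y(u)&&\text{where }X(uv)=X(u'v').
    \end{align*}
    In both cases $|z|_w\leq Cn$ at the Archimedean places.
    At the other places $|z|_w$ is bounded by a constant, which is $1$ for all but finitely many $w$.
    Hence, for a fixed integer $b\geq1$, the number $bz$ is an algebraic integer whose conjugates are $O(n)$.
    There are at most $(n+1)^C$ such $z$, and taking norms shows that $|z|\geq(n+1)^{-C}$ if $z\neq0$.
\end{proof}
If the IFS is not algebraic, we let $U$ denote the code of its model from Lemma~\ref{l:model}.
It remains true that $X(v)$ determines $U(v)$, and that $U(v)$ leaves at most $(n+1)^C$ possible values of $X(v)$.

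\subsection{Equilibrium states}
Let $\cM$ be the compact convex set of measures on $\cI^\Z$ which are invariant under the shift $\sigma$.
Suppose $\omega$ has law $m\in\cM$.
We write $\omega^n=\omega_0\cdots\omega_{n-1}$, and $X_n,Y_n,V_n,U_n$ for the values of $X,Y,V,U$ at $\omega^n$.
Set
\[
    h(m)=\lim_{n\to\infty}\frac{H(\omega^n)}{n},\qquad g(m)=\lim_{n\to\infty}\frac{H(X_n)}{n},\qquad a(m)=\lim_{n\to\infty}\frac{H(V_n)}{n}.
\]
The sequences $H(\omega^n)$, $H(X_n)$, $H(\omega^n\mid U_n)+C$ and $H(\omega^n\mid V_n)+C$ are subadditive, and $H(X_n\mid U_n)\leq C\log(n+1)$.
It follows that the limits exist, that $h$, $g$, $h-g$ and $h-a$ are affine and upper semicontinuous on $\cM$, and that
\begin{equation}\label{e:rates}
    H(\omega^n)\geq nh,\qquad H(X_n)\geq ng,\qquad H(\omega^n\mid U_n)\geq n(h-g)-C.
\end{equation}
Clearly $a\leq\min\{1,g\}$.

For a random word $W$, put $D(W)=-H(W)-\E\log p_W$, and let $D(m)=\lim_nD(\omega^n)/n$.
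Then $D(m)\geq0$, with equality only for $m=p^\Z$.
If $W$ has length $n$, we obtain an ergodic measure $m_W\in\cM$ by concatenating independent copies of $W$ and averaging over $n$ shifts.
It satisfies $D(m_W)=D(W)/n$ and, by \eqref{e:super},
\begin{equation}\label{e:block}
    H(X(W))-C\log(n+1)\leq H(U(W))-C\leq n\,g(m_W)\leq H(X(W)).
\end{equation}
\begin{definition}
    For $q>0$, set $T(q)=\min_{m\in\cM}\{qD(m)+(q-1)g(m)\}$.
    A measure attaining the minimum is an \emph{equilibrium state} for $q$.
\end{definition}
The function being minimized is $q\alpha-g$, where $\alpha=D+g$ is lower semicontinuous.
So the equilibrium states form a non-empty compact face of $\cM$, and almost every ergodic component of an equilibrium state is again one.
\begin{lemma}\label{l:diff}
    If there is only one equilibrium state $m$ for $q$, then $T'(q)$ exists and equals $\alpha(m)$.
\end{lemma}
\begin{proof}
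    Let $m_k$ be equilibrium states for $q_k\downarrow q$, converging to some $m'$.
    Since $\alpha(m_k)$ is a supergradient of the concave function $T$ at $q_k$, we have $\alpha(m_k)\to T'(q+)$ and $g(m_k)\to qT'(q+)-T(q)$.
    By semicontinuity, $\alpha(m')\leq T'(q+)$ and $g(m')\geq qT'(q+)-T(q)$.
    As $q\alpha(m')-g(m')\geq T(q)$, both are equalities, and $m'=m$.
    The left derivative is treated in the same way.
\end{proof}

\section{Entropy growth for ergodic measures}
In this section the IFS is arbitrary and $m$ is ergodic.
We write $a=a(m)$, $g=g(m)$ and $X_\infty=\lim_nX_n$.
Let $\zeta$ be any auxiliary random variable independent of $\omega$, and let $\cP_n$ be the $\sigma$-algebra generated by $\zeta$ and $(\omega_k)_{k<n}$.
Recall that
\begin{equation}\label{e:mutual}
    I(\omega^n;\cP_0)=H(\omega^n)-nh(m)=o(n).
\end{equation}

\subsection{Conditional measures}
Let $\theta_\omega$ be the conditional law of $X_\infty$ given $\cP_0$, and set $e(t)=\E H_t(\theta_\omega)$.
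By \eqref{e:mutual}, $e(t)/t\to a$.
Given an integer $r\geq1$ and a probability measure $\theta$ on $[0,1]$, define the dyadic increments
\[
    \Delta_i(\theta)=\frac{H_{(i+r)\gamma}(\theta)-H_{i\gamma}(\theta)}{r\gamma}\in[0,1].
\]
\begin{lemma}\label{l:uniform}
    Let $0<\epsilon<(1-a)/2$.
    Write $b_n(\theta)$ for the proportion of $i\in\{1,\ldots,n\}$ with $\Delta_i(\theta)\geq1-2\epsilon$.
    If $r$ is large enough, then $\E\,b_n(\theta_\omega)\leq\epsilon$ for all large $n$.
\end{lemma}
\begin{proof}
    Conditioning on the first $\fl{s}$ letters gives, for $s,t\geq0$,
    \begin{equation}\label{e:incr}
        H_{s+t}(\theta_\omega)-H_s(\theta_\omega)\geq\E\bigl[H_t(\theta_{\sigma^{\fl{s}}\omega})\mid\cP_0\bigr]-C.
    \end{equation}
    Fix an integer $t$ and sum over $s=0,\ldots,n-1$.
    The left side becomes $tH_n(\theta_\omega)+O_t(1)$.
    By the mean ergodic theorem, $H_n(\theta_\omega)/n\geq(e(t)-C)/t$ up to an error tending to $0$ in $L^1$.
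    Since $t$ is arbitrary and $e(n)/n\to a$, we conclude that $H_t(\theta_\omega)/t\to a$ in $L^1$.

    Applying \eqref{e:incr} again, $\E(a-\Delta_i(\theta_\omega))^+\leq\rho_r$ for every $i$, where $\rho_r\to0$ as $r\to\infty$.
    On the other hand, the average of $\E\Delta_i(\theta_\omega)$ over $i\leq n$ tends to $a$.
    So the average of $\E(\Delta_i(\theta_\omega)-a)^+$ is at most $\rho_r+o(1)$, and Markov's inequality completes the proof.
\end{proof}

\subsection{An entropy growth estimate}
We use Hochman's inverse theorem in the following form, obtained by averaging its conclusion over the components at each scale.
\begin{theorem}[{\cite[Thm.~2.7]{hoc2014}}]\label{t:hochman}
    For every $\epsilon>0$ and $r\geq1$, there is $\delta\in(0,1)$ such that the following holds for all large $n$.
    Suppose $\theta,\nu$ are probability measures on $[0,1]$ with $H_{n\gamma}(\theta*\nu)<H_{n\gamma}(\theta)+\delta n\gamma$.
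    Then all but at most $\epsilon n$ of the indices $i\in\{1,\ldots,n\}$ satisfy $\Delta_i(\theta)\geq1-2\epsilon$ or $\Delta_i(\nu)\leq2\epsilon$.
\end{theorem}
We need a version in which the summands may be dependent.
\begin{proposition}\label{p:growth}
    Let $\xi\in\R$ and $G$ be $\cP_0$-measurable random variables with finitely many values, such that $G$ determines $\fl{\xi}$.
    The following hold as $L\to\infty$, uniformly in $\zeta$, $\xi$ and $G$.
    \begin{enumerate}
        \item $H_L(\xi+X_\infty\mid G)\geq(a-o(1))L$.
        \item If $a<1$, then for each $\epsilon>0$ there is $\eta>0$ such that, for large $L$,
            \[
                H_L(\xi\mid G)\geq\epsilon L\quad\Longrightarrow\quad H_L(\xi+X_\infty\mid G)\geq(a+\eta)L.
            \]
    \end{enumerate}
\end{proposition}
\begin{proof}
    For (i), condition on $\cP_0$ to get the lower bound $e(L)-C$.

    For (ii), set $\epsilon_1=\min\{\epsilon/10,(1-a)/3\}$.
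    Choose $r$ from Lemma~\ref{l:uniform} and then $\delta$ from Theorem~\ref{t:hochman}, both for $\epsilon_1$.
    Let $k$ be a large integer and write $b=b_{\fl{k/\gamma}}$.
    Then all probability measures $\theta,\nu$ on $[0,1]$ satisfy
    \begin{equation}\label{e:window}
        H_k(\theta*\nu)\geq H_k(\theta)+\delta\bigl(H_k(\nu)-kb(\theta)-4\epsilon_1k\bigr)-C.
    \end{equation}
    Indeed, if the hypothesis of Theorem~\ref{t:hochman} fails, this follows from $H_k(\nu)\leq k+C$.
    If it holds, then the bracket is negative, because $\sum_{i\leq k/\gamma}\Delta_i(\nu)=H_k(\nu)/\gamma+O(r)$.
    In that case we use the trivial bound $H_k(\theta*\nu)\geq H_k(\theta)-C$.

    Let $N=\fl{L/k}$, and for $0\leq j\leq N$ put
    \[
        R_j=\fl{\lambda^{-jk}(\xi+X_\infty)},\qquad G_j=(G,\fl{\lambda^{-jk}\xi},\omega^{jk}),\qquad B_j=\omega_{jk}\cdots\omega_{(j+1)k-1}.
    \]
    Let $\xi_j$ be the fractional part of $\lambda^{-jk}\xi$, and let $\nu_j$ be its conditional law given $G_j$.
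    Each of $G_j$ and $R_{j+1}$ leaves at most $C$ values for $R_j$, so
    \begin{equation}\label{e:step}
        H(R_{j+1}\mid G)-H(R_j\mid G)\geq H(R_{j+1}\mid G_j)-C\geq H_k(\xi_j+X(B_j)\mid G_j)-C.
    \end{equation}

    Let $\pi$ and $\pi'$ be the conditional laws of $B_j$ given $\cP_{jk}$ and given $\omega^{jk}$, respectively.
    By stationarity and martingale convergence, $\E\|\pi-\pi'\|\to0$ in total variation as $j\to\infty$, at a rate depending only on $m$ and $k$.
    Now $\pi'$ is a function of $G_j$, and $(\xi_j,G_j)$ is $\cP_{jk}$-measurable.
    Hence the conditional law of $(\xi_j,B_j)$ given $G_j$ is at expected distance at most $2\E\|\pi-\pi'\|$ from $\nu_j\times\pi$.
    The entropy $H_k$ involves a fixed finite number of intervals, so it is uniformly continuous in total variation.
    Thus for $j\geq j_0(m,k)$, by \eqref{e:window} and Lemma~\ref{l:uniform},
    \begin{align*}
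        H_k(\xi_j+X(B_j)\mid G_j)&\geq\E H_k(\theta_{\sigma^{jk}\omega}*\nu_j)-C\\
        &\geq e(k)+\delta\bigl(H_k(\xi_j\mid G_j)-5\epsilon_1k\bigr)-C.
    \end{align*}
    Moreover, by the chain rule and \eqref{e:mutual},
    \[
        \sum_{j<N}H_k(\xi_j\mid G_j)\geq H_{Nk}(\xi\mid G,\omega^L)-CN\geq H_L(\xi\mid G)-CN-o(L).
    \]
    Summing \eqref{e:step} over $j<N$ therefore gives
    \[
        H_L(\xi+X_\infty\mid G)\geq\bigl(e(k)/k+\delta\epsilon/2-C/k-o(1)\bigr)L.
    \]
    Since $\delta$ does not depend on $k$, we may take $\eta=\delta\epsilon/4$ and $k$ large.
\end{proof}

\subsection{The dimension of an ergodic measure}
We now identify $a(m)$.
\begin{proposition}\label{p:dim}
    Every ergodic $m$ satisfies $a(m)=\min\{1,g(m)\}$.
\end{proposition}
For Bernoulli measures this is the equicontractive case of \cite{kk2026,oai2026}, and under exponential separation it is due to Jordan and Rapaport \cite{jr2021}.
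We first show that the entropy of a block cannot be spread too thinly over the scales.
The proof uses averaged entropy and two-point decompositions as in Varj\'u \cite{var2019}.
The idea of exploiting the small entropy of a sum of many independent copies also appears in \cite{kk2026}.
\begin{lemma}\label{l:windows}
    For each $c>0$ there is $c'>0$ such that the following holds for all large $k$.
    If $W$ is a random word of length $k$ and $\xi=X(W)$ satisfies $H(\xi)-H_k(\xi)\geq ck$, then $H_{(j+1)k}(\xi)-H_{jk}(\xi)\geq c'k$ for some integer $j\geq1$.
\end{lemma}
\begin{proof}
    For a real random variable $Z$ with finitely many values and $s\in\R$, set
    \[
        \Gamma(Z,s)=\int_0^1H\bigl(\fl{2(\lambda^{-s}Z+x)}\bigm|\fl{\lambda^{-s}Z+x}\bigr)\,dx.
    \]
    This is non-negative, concave in the law of $Z$, and invariant under translations of $Z$.
    It equals $\bar H_{s+\gamma}-\bar H_s$, where $\bar H_s=\int_0^1H(\fl{\lambda^{-s}Z+x})\,dx$.
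    Hence
    \begin{equation}\label{e:integral}
        \int_\R\Gamma(Z,s)\,ds=\gamma H(Z),\qquad\int_t^{t'}\Gamma(Z,s)\,ds=\gamma\bigl(H_{t'}(Z)-H_t(Z)\bigr)+O(1).
    \end{equation}
    A \emph{pair at scale $n\in\Z$} is a measure $(\delta_y+\delta_z)/2$ with $\lambda^{n+1}/2<|y-z|\leq\lambda^n/2$.
    For such a pair and $n-1<s\leq n$, we have $\Gamma=\gamma\lambda^{-s}|y-z|\geq1/C$.
    Let $w(n)$ be the largest mass of a mixture of pairs at scale $n$ which is dominated by the law of $\xi$.
    Let $w_j$ be the average of $w(n)$ over $jk\leq n<(j+1)k$, and let $\Gamma_j$ be the average of $\Gamma(\xi,s)$ over $jk\leq s<(j+1)k$.

    We first bound the $w_j$.
    Let $\xi_1,\ldots,\xi_t$ be independent copies of $\xi$, and put $Z=\sum_i\lambda^{n_i}\xi_i$ with integers $0\leq n_i<2k$.
    The value of $Z$ is determined by the number of times each letter occurs in each of $3k$ positions, so $H(Z)\leq Ck\log(t+1)$.
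    By concavity and translation invariance,
    \[
        \Gamma(Z,s)\geq C^{-1}\Bigl(1-\prod_{i=1}^t\bigl(1-w(\lceil s\rceil-n_i)\bigr)\Bigr).
    \]
    Choose the $n_i$ independently and uniformly.
    If $(j+1)k\leq\lceil s\rceil<(j+2)k$, then $w(\lceil s\rceil-n_i)$ has mean at least $w_j/2$.
    So $\Gamma(Z,s)$ has mean at least $1/C$ whenever $w_j\geq1/t$.
    By \eqref{e:integral}, $\#\{j:w_j\geq1/t\}\leq C\log(t+1)$ for all $t\geq1$.
    In particular, $\sum_jw_j^{1/8}\leq C$.

    Next we bound $\Gamma(\xi,s)$ in terms of $w$.
    In each cell of the translated grid of mesh $\lambda^s$, select the half with smaller mass.
    Let $\rho$ be the total selected mass, averaged over $x$.
    Then $\Gamma(\xi,s)$ is at most the binary entropy of $\rho$, which is at most $C\rho^{1/2}$.
    Couple each selected half with an equal mass from the other half of its cell, and average over $x$.
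    This gives a mixture of pairs of total mass $2\rho$, dominated by the law of $\xi$.
    The average mass within distance $\rho\lambda^s/2$ of the midpoints of the cells is $\rho$.
    So pairs of total mass at least $\rho$ have $\rho\lambda^s/2<|y-z|<\lambda^s$, and therefore
    \[
        \Gamma(\xi,s)^4\leq C\rho^2\leq C\sum_{n>s-\gamma-1}\lambda^{n-s}w(n).
    \]
    By Jensen's inequality, $\Gamma_j^4\leq C\sum_{i\geq j-1}\lambda^{i-j}w_i$.
    Hence $\sum_{j\geq1}\Gamma_j^{1/2}\leq C\sum_iw_i^{1/8}\leq C$.
    But $\sum_{j\geq1}\Gamma_j\geq\gamma c/2$ by \eqref{e:integral}.
    Thus $\Gamma_j\geq c^2/C$ for some $j\geq1$, and we conclude by \eqref{e:integral}.
\end{proof}
\begin{proof}[Proof of Proposition~\ref{p:dim}]
    Suppose for contradiction that $a<\min\{1,g\}$, and let $k$ be large.
    Lemma~\ref{l:windows} applies to $\omega^k$ with $c=(g-a)/2$, and gives $c'$ and $j$.

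    Let $\mathcal{S}$ be the set of integers $\fl{-\log|X(u)-X(v)|}$, where $u,v\in\cI^k$ and $X(u)\neq X(v)$.
    We claim that $\#\mathcal{S}\leq Ck^2$.
    Indeed, we can choose $M\geq\#\mathcal{S}/C$ such differences, each at most a third of the preceding one in modulus.
    Their $2^M$ subset sums are distinct.
    Each is an integer combination of the $\lambda^nd_i$, $n<k$, with coefficients bounded by $M$.
    So $2^M\leq(2M+1)^{k\#\cI}$, which proves the claim.

    Let $N\geq4j$ and $\xi_b=X_k\circ\sigma^{bk}$ for $0\leq b<N$.
    For $i\geq1$, let $Q_i(x)$ be the dyadic interval containing $x$ with length in $(\lambda^{ik}/2,\lambda^{ik}]$.
    For $i\leq0$, let $Q_i$ be constant.
    Put $h_i=H(Q_{i+1}(X_k)\mid Q_i(X_k))$, so that $\sum_ih_i=H(X_k)$ and $h_j\geq c'k-C$.
    For $t\geq0$, set
    \[
        F_t=(Q_{t-b}(\xi_b))_{0\leq b<N},\qquad\epsilon_t=\sum_{0\leq b<N}h_{t-b}-H(F_{t+1}\mid F_t)\geq0.
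    \]
    By \eqref{e:rates}, $\sum_t\epsilon_t=NH(X_k)-H(\xi_0,\ldots,\xi_{N-1})\leq N(H(X_k)-gk)$.
    Since $H(X_k)-gk=o(k)$, at least $N/2$ values of $t\in[j,N)$ satisfy $\epsilon_t\leq c'k/4$.

    Fix such a $t$.
    Let $F'$ be obtained from $F_{t+1}$ by replacing the coordinate $b=t-j$ by that of $F_t$.
    Then
    \[
        H(F_{t+1}\mid F')=H(F_{t+1}\mid F_t)-H(F'\mid F_t)\geq h_j-\epsilon_t.
    \]
    For $i\geq1$, two distinct values of $X_k$ in the same interval $Q_i$ differ by at most $\lambda^s$ for some $s\in\mathcal{S}$ with $s\geq ik$.
    Hence $F_t$ determines $X_{tk}=\sum_{b<t}\lambda^{bk}\xi_b$ up to an error of
    \[
        \sum_{s\in\mathcal{S}}\ \sum_{b:\,bk+s\geq tk}\lambda^{bk+s}\leq Ck^2\lambda^{tk}.
    \]
    Likewise, $F'$ determines $X_{tk}-\lambda^{(t-j)k}\xi_{t-j}$ up to $Ck^2\lambda^{(t+1)k}$.
    Thus $F'$ leaves at most $Ck^2$ values for $V_{tk}$, and the pair $(F',\fl{\lambda^{-k}Y_{tk}})$ leaves at most $Ck^2$ values for $F_{t+1}$.
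    Consequently,
    \[
        H_k(Y_{tk}\mid V_{tk})\geq H_k(Y_{tk}\mid F')-C\log k\geq h_j-\epsilon_t-C\log k\geq c'k/2.
    \]

    Now apply Proposition~\ref{p:growth} at time $tk$, with $\xi=Y_{tk}$, $G=V_{tk}$ and $L=k$.
    The increment $H_{(t+1)k}(X_\infty)-H_{tk}(X_\infty)$ is at least $(a-o(1))k$ for every $t$.
    For at least half of the $t<N$, it is at least $(a+\eta)k-C$, where $\eta>0$ does not depend on $k$.
    For $k$ large and $N\to\infty$, this contradicts $H_n(X_\infty)/n\to a$.
\end{proof}

\section{Uniqueness of equilibrium states}\label{s:unique}
In this section we prove Theorem~\ref{t:unique}.
Passing to the model of Lemma~\ref{l:model} only changes the base of the logarithm, and divides $D$ and $g$ by $\log\lambda'/\log\lambda\geq1$.
This preserves both the equilibrium states and the condition $g<1$.
We therefore assume throughout the section that the IFS is algebraic.

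Let $N$ be large and set $L=\lceil C_1\log N\rceil$.
By Lemma~\ref{l:code}(ii), we may fix $C_1$ so that every random word $A$ of length at most $2N$ satisfies
\begin{equation}\label{e:hidden}
    H(X(A)\mid U(A))=H_L(Y(A)\mid U(A))\leq L.
\end{equation}
We call this quantity the \emph{hidden entropy} of $A$.
All terms $o(\cdot)$ below refer to $N\to\infty$.

\subsection{Releasing hidden entropy}
Hidden entropy is what can be lost at a junction.
The next proposition shows that a state with $g<1$ reduces it to $o(\log N)$.
\begin{proposition}\label{p:release}
    Let $m$ be ergodic with $g=g(m)<1$.
    \begin{enumerate}
        \item For each $\epsilon>0$ there is an integer $M$ such that the following holds for all large $N$.
            If $A$ is any random word of length at most $N$, and $B$ is an independent copy of $\omega^{ML}$, then
            \[
                H(U(AB))\geq H(X(A))+gML-2\epsilon L.
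            \]
        \item $\frac{1}{N}\sum_{n\leq N}H(X_n\mid U_n)=o(\log N)$.
    \end{enumerate}
\end{proposition}
\begin{proof}
    Fix $\epsilon>0$.
    By Proposition~\ref{p:dim}, $a(m)=g$.
    Let $A$ be a $\cP_0$-measurable random word of length at most $2N$.
    Since $U$ determines $V$, it follows from \eqref{e:concat} and \eqref{e:chain} that
    \[
        H(U(A\omega^L))-H(U(A))\geq H_L(Y(A)+X_\infty\mid U(A))-C.
    \]
    By \eqref{e:hidden} and Proposition~\ref{p:growth}, there is $\eta>0$ such that
    \begin{equation}\label{e:release}
        H(U(A\omega^L))-H(U(A))\geq
        \begin{cases}
            (g-o(1))L&\text{always},\\
            (g+\eta)L&\text{if }H(X(A)\mid U(A))\geq\epsilon L.
        \end{cases}
    \end{equation}
    By stationarity, this may be applied starting at any time.

    For (i), take $M\geq1/\eta$, $\zeta=A$ and $B=\omega^{ML}$.
    Put $A_j=A\omega^{jL}$ and $u_j=H(U(A_j))$.
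    By \eqref{e:hidden}, $u_0\geq H(X(A))-L$.
    If $A_j$ has hidden entropy at least $\epsilon L$ for every $j<M$, then \eqref{e:release} gives $u_M\geq H(X(A))+gML$.

    Otherwise $u_j\geq H(X(A_j))-\epsilon L$ for some $j<M$.
    By independence, Lemma~\ref{l:code}(iii) and \eqref{e:rates},
    \[
        H(X(A_j))\geq H(X(A))+gjL-C\log(ML+1).
    \]
    The last term is $o(L)$.
    Applying the first case of \eqref{e:release} to the remaining $M-j$ steps gives the claim.

    For (ii), note that $H(U_n)=gn+o(n)$ as $n\to\infty$, so
    \[
        \sum_{n=1}^N\bigl(H(U_{n+L})-H(U_n)\bigr)\leq\sum_{n=N+1}^{N+L}H(U_n)=(g+o(1))NL.
    \]
    By \eqref{e:release}, only $o(N)$ values of $n\leq N$ satisfy $H(X_n\mid U_n)\geq\epsilon L$.
    Since $H(X_n\mid U_n)\leq L$ and $\epsilon$ is arbitrary, the result follows.
\end{proof}

\subsection{Switching between two states}
We now estimate the entropy gained from a random switching time.
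\begin{lemma}\label{l:switch}
    Let $m'\neq m$ be ergodic, let $0\leq\ell\leq\sqrt{N}$, and let $J$ be uniform on $\{0,\ldots,N\}$.
    Let $W$ be a random word with the following property.
    Given $J$, its first $J$ letters are distributed according to $m'$, and the $N-J$ letters after the first $J+\ell$ are distributed according to $m$.
    Then $I(W;J)\geq\frac14\log N$ for all large $N$.
\end{lemma}
\begin{proof}
    Choose a function $f$ of the letters $\omega_0,\ldots,\omega_{r-1}$ with $\int f\,dm'>0>\int f\,dm$.
    Extend $W$ by a fixed letter, and set $s_j=\sum_{i<j}f(\sigma^iW)$ for $0\leq j\leq N$.
    For $j<J$, the difference $s_J-s_j$ is a backward ergodic sum for $m'$, apart from at most $r$ terms.
    For $j>J$, the difference $s_j-s_J$ is a forward ergodic sum for $m$, apart from at most $\ell+r$ terms.

    By the ergodic theorem, with probability $1-o(1)$ we have $s_j<s_J$ whenever $|j-J|\geq N^{2/3}$.
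    On this event, the first maximizer of $s_j$ is within $N^{2/3}$ of $J$.
    This maximizer is a function of $W$, so $H(J\mid W)\leq(\frac23+o(1))\log N$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{t:unique}]
    Suppose $m'\neq m$ is another ergodic equilibrium state, with $g(m')<1$ in case (ii).
    It suffices to derive a contradiction.
    Let $J$ be uniform on $\{0,\ldots,N\}$.
    In each case we build a word $W$ of some length $n$ from pieces which are independent given $J$.
    The first $J$ letters follow $m'$ and the remaining pieces follow $m$.
    For a function $\Phi$ on $\cM$, write
    \[
        \langle\Phi\rangle=\E\bigl[J\Phi(m')+(n-J)\Phi(m)\bigr].
    \]
    Since both states are equilibrium states, $q\langle D\rangle+(q-1)\langle g\rangle=nT(q)$.
    By \eqref{e:rates} and Lemma~\ref{l:switch}, we will have
    \begin{equation}\label{e:gain}
        D(W)\leq\langle D\rangle-I(W;J)\leq\langle D\rangle-\tfrac14\log N.
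    \end{equation}

    (i) Choose $\epsilon>0$ with $4\epsilon C_1<q/4$.
    Take $M$ from Proposition~\ref{p:release}(i), and set $\ell=ML$.
    Let $W=A'B'AB$, where $A'$ has length $J$ and follows $m'$.
    The pieces $B'$, $A$ and $B$ follow $m$ and have lengths $\ell$, $N-J$ and $\ell$.
    Thus $n=N+2\ell$.
    Given $J$, we apply \eqref{e:super} to $A'B'$ and $AB$, and then Proposition~\ref{p:release}(i) to each of them.
    With \eqref{e:rates}, this gives
    \[
        H(U(W))\geq H(U(W)\mid J)\geq\langle g\rangle-4\epsilon L-C.
    \]
    Since $q\leq1$, it follows from \eqref{e:block} and \eqref{e:gain} that
    \[
        nT(q)\leq qD(W)+(q-1)\,n\,g(m_W)\leq nT(q)-\tfrac q4\log N+4\epsilon L+C.
    \]
    This is impossible for large $N$.

    (ii) Let $W=A'A$, where $A'$ has length $J$ and follows $m'$, and $A$ has length $N-J$ and follows $m$.
    Thus $n=N$.
    For both states, \eqref{e:rates} gives
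    \[
        H(\omega^k\mid X_k)\geq k(h-g)-H(X_k\mid U_k)-C.
    \]
    Both $J$ and $N-J$ are uniform, so by Proposition~\ref{p:release}(ii),
    \[
        H(W\mid X(W))\geq H\bigl(W\mid J,X(A'),X(A)\bigr)\geq\langle h-g\rangle-o(\log N).
    \]
    Since $\E\log p_W=-\langle D+h\rangle$, we obtain
    \[
        D(W)+H(X(W))=-\E\log p_W-H(W\mid X(W))\leq\langle D+g\rangle+o(\log N).
    \]
    Since $q>1$, it follows from \eqref{e:block} and \eqref{e:gain} that
    \[
        nT(q)\leq D(W)+(q-1)\bigl(D(W)+H(X(W))\bigr)\leq nT(q)-\tfrac14\log N+o(\log N).
    \]
    This is again impossible for large $N$.
\end{proof}

\section{The $L^q$-spectrum and examples}
We now return to an arbitrary equicontractive IFS.

\subsection{A variational formula}
\begin{proposition}\label{p:var}
    For every $q>0$,
    \begin{equation}\label{e:var}
        \tau(q)=\inf_{m\in\cM}\bigl\{qD(m)+(q-1)\min\{1,g(m)\}\bigr\}.
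    \end{equation}
    In particular, $\tau(q)=\min\{q-1,T(q)\}$ for $q\geq1$.
\end{proposition}
\begin{proof}
    For $q>0$, packings may be replaced by grids, and $\mu$ by its discretization at scale $\lambda^n$.
    Thus $\tau(q)=\liminf_n\tau_n/n$, where
    \[
        \tau_n=-\log\sum_{j\in\Z}\Bigl(\sum_{\substack{u\in\cI^n\\V(u)=j}}p_u\Bigr)^q=\min_W\bigl\{qD(W)+(q-1)H(V(W))\bigr\}.
    \]
    Here $W$ ranges over random words of length $n$.
    The second equality follows by optimizing first on each fibre of $V$, and then over the law of $V(W)$.

    Taking $W=\omega^n$ and using Proposition~\ref{p:dim}, we see that $\tau(q)$ is at most the expression in \eqref{e:var} for each ergodic $m$.
    For general $m$, the ergodic measures $m_{\omega^k}$ satisfy $D(m_{\omega^k})\to D(m)$ and $g(m_{\omega^k})\to g(m)$ by \eqref{e:block}.
    This proves the upper bound for $\tau(q)$.

    If $q\leq1$, the lower bound holds since, by \eqref{e:block}, every $W$ satisfies
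    \[
        H(V(W))\leq\min\{n+C,H(X(W))\}\leq n\min\{1,g(m_W)\}+C\log(n+1).
    \]

    If $q>1$, let $W_n$ be minimizers along a subsequence with $\tau_n/n\to\tau(q)$.
    Then
    \[
        \tau_n=-H(W_n)-(q-1)H(W_n\mid V(W_n))-q\E\log p_{W_n}.
    \]
    Extend $W_n$ by a fixed letter and average its law over the first $n$ shifts.
    Passing to a further subsequence, these averages converge to some $m\in\cM$.
    Both $H(W)$ and $H(W\mid V(W))+C$ are subadditive under concatenation and concave in the law of $W$.
    Cut $W_n$ into blocks of length $k$ in each of the $k$ possible ways, and average.
    This gives
    \[
        \tau(q)\geq-\frac{H(\omega^k)+(q-1)(H(\omega^k\mid V_k)+C)}{k}-q\int\log p_{\omega_0}\,dm.
    \]
    Letting $k\to\infty$, we find $\tau(q)\geq qD(m)+(q-1)a(m)$.
    This function of $m$ is affine and lower semicontinuous, so it attains its minimum at an ergodic measure.
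    Proposition~\ref{p:dim} completes the proof.
\end{proof}

\subsection{Differentiability}\label{ss:diff}
\begin{proof}[Proof of Theorem~\ref{t:main}]
    First let $q>1$.
    If $q<q_0$, then $\tau$ is linear near $q$ by concavity.
    If $q>q_0$, then $\tau=T$ near $q$ and $T(q)<q-1$.
    Since $D\geq0$, every equilibrium state satisfies $g(m)\leq T(q)/(q-1)<1$.
    By Theorem~\ref{t:unique}(ii) there is only one, and Lemma~\ref{l:diff} applies.

    Next let $0<q<1$ and $\kappa=(1-q)/q$.
    For $0\leq y\leq\bar g:=\max_{\cM}g$, set
    \[
        \psi(y)=\min\{D(m):g(m)\geq y\}.
    \]
    This function is convex and lower semicontinuous.
    By Proposition~\ref{p:var},
    \begin{equation}\label{e:legendre}
        \frac{\tau(q)}{q}=\min_{0\leq y\leq\min\{1,\bar g\}}\bigl(\psi(y)-\kappa y\bigr),\qquad\frac{T(q)}{q}=\min_{0\leq y\leq\bar g}\bigl(\psi(y)-\kappa y\bigr).
    \end{equation}
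    The first minimum is differentiable in $\kappa$ wherever its minimizer is unique.

    Suppose it has two minimizers $y_1<y_2\leq1$.
    The convex function $\psi(y)-\kappa y$ is then constant on $[y_1,y_2]$, so both points also attain the second minimum.
    A measure $m_i$ attaining $\psi(y_i)$ is therefore an equilibrium state with $g(m_i)=y_i$.
    Since $y_1<1$, some ergodic component of $m_1$ is an equilibrium state with $g<1$.
    As $m_1\neq m_2$, this contradicts Theorem~\ref{t:unique}(i).

    Finally, let $q=1$.
    The only equilibrium state is $p^\Z$.
    By Lemma~\ref{l:diff} and Proposition~\ref{p:var}, $\tau'(1+)=y_*:=\min\{1,g(p^\Z)\}$.
    Also, $\psi(y)=0$ exactly when $y\leq g(p^\Z)$.
    So the first minimum in \eqref{e:legendre} has right derivative $-y_*$ at $\kappa=0$, which gives $\tau'(1-)=y_*$.
    Since $\tau'(1)$ exists, it equals $\dimH\mu$ by Ngai's theorem \cite{nga1997}.

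    If $\dimH\mu<1$, then $q_0=1$ by concavity.
    A differentiable concave function is continuously differentiable, which proves the last statement.
\end{proof}

\subsection{Bernoulli convolutions}\label{ss:bern}
We first recall that the exceptional point can occur, as observed in \cite{bf2021}.
Take the maps $2x/3$ and $2x/3+1/3$ with probabilities $3/4$ and $1/4$.
There are no exact overlaps, since $2/3$ is not an algebraic integer.
Hence $g=h$ and
\[
    T(q)=\frac{\log\bigl((3/4)^q+(1/4)^q\bigr)}{\log(2/3)}.
\]
This function is strictly concave, with $T'(1)>1$ and $\lim_{q\to\infty}T'(q)<1$.
So it crosses the line $q-1$ transversally at some $q_0>1$, where $\tau$ is not differentiable.

\begin{proof}[Proof of Corollary~\ref{c:bern}]
    The first statement is a special case of Theorem~\ref{t:main}.
    For the two quartic Salem numbers in $(1,2)$, Cheng, Fang, Ma and Zhang \cite{cfmz2026} proved that the unbiased Bernoulli convolution has Hausdorff dimension less than $1$.
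    So the last part of Theorem~\ref{t:main} applies.
\end{proof}

More generally, let $1/\lambda\in(1,2)$ be any Salem number and let $\mu$ be the unbiased Bernoulli convolution.
Feng \cite[Thm.~1.1]{fen2012} proved that $\dimH K(\alpha)=\tau^*(\alpha)$ on the interval $[\tau'(+\infty),\tau'(0+)]$.
The linear segments of $\tau^*$ on this interval correspond to the phase transitions with $q>0$.
By Theorem~\ref{t:main}, this part of the dimension spectrum is therefore strictly concave, apart from at most one segment.
If the segment exists, it has slope $q_0$ and ends at the point $(1,1)$.

\end{document}
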